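\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\theenumi}{\alph{enumi}}

\title[Base point freeness and class groups of klt 3-folds]
{On base point freeness and class groups of klt 3-folds in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

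\begin{document}

\begin{abstract}
In characteristics $2$, $3$ and $5$ we construct a projective klt 3-fold $Y$ and a Cartier divisor $L$ such that $L$ and $L-K_Y$ are nef and big, but $|mL|$ has a fixed divisor whenever $m$ is prime to the characteristic. The cause is local: the completed local rings of klt 3-folds in characteristic $p>0$ all have finitely generated class groups if and only if $p>5$. In every positive characteristic we also find an isolated terminal singularity whose completion has infinitely many torsion divisor classes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(Y,\Delta)$ be a complex projective klt pair and let $L$ be a nef Cartier divisor such that $L-(K_Y+\Delta)$ is nef and big. The base point free theorem of Kawamata and Shokurov \cite[Theorem 3.3]{KM98} states that $|mL|$ is free for \emph{every} large integer $m$. Because two consecutive multiples are free, a Cartier divisor which is numerically trivial on the fibres of an extremal contraction is pulled back from the base. This is part of the contraction theorem of the Minimal Model Program (MMP).

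The proof uses Kawamata--Viehweg vanishing, which is not available in characteristic $p>0$. For 3-folds with $p>5$ the divisor $L$ is nevertheless semiample (see \cite{BW17}). Bernasconi \cite{Ber21b} proved that all large multiples of $L$ are free if $L\not\equiv0$ and $p$ is large, and the vanishing theorem of Arvidsson, Bernasconi and Lacini \cite{ABL22} shows that $p>5$ is enough. In the other direction, Tanaka \cite[Theorem 1.2]{Tan20} gave counterexamples for $p=2,3$ in which $L$ has numerical dimension one. These works leave open whether the bound $p>5$ in Bernasconi's theorem is optimal, and whether any bound is needed for big divisors, that is, for birational contractions. Our first result settles both questions. Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

\begin{theorem}\label{t-bpf}
Let $p\in\{2,3,5\}$. There exist a projective $\Q$-factorial klt 3-fold $Y$ over $k$, a prime divisor $E$ and a Cartier divisor $L$ on $Y$ such that
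\begin{enumerate}
\item $L$ and $L-K_Y$ are nef and big;
\item $E$ lies in the base locus of $|mL|$ for every $m>0$ prime to $p$;
\item $(Y,\frac12E)$ is klt, and there is a $(K_Y+\frac12E)$-negative extremal contraction $f\colon Y\to Z$ of $E$ to a point, such that $L\equiv_f0$ but $\MO_Y(L)$ is not the pull-back of a line bundle on $Z$.
\end{enumerate}
\end{theorem}

The obstruction to descending $L$ lies in the local class group of $Z$. In characteristic $0$, the class group of a klt singularity is finitely generated, even after completion, because klt singularities are rational (see \cite[Proposition 2.11]{BGLM24} and the references in its proof). In characteristic $p$ the group is finite for klt surface singularities \cite{Lip69}, and its torsion is finite for strongly $F$-regular singularities \cite{Pol22}. Many klt singularities which are not Cohen--Macaulay are now known \cite{CT19,Tot19,Yas19,Ber21a,ABL22,Tot24,Pos25}. To our knowledge, it had not been decided whether finite generation survives. We give the complete answer in dimension three.

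\begin{theorem}\label{t-cl}
The group $\Cl(\widehat{\MO}_{X,x})$ is finitely generated for every closed point $x$ of every klt 3-fold $X$ over $k$ if and only if $p>5$. For $p\in\{2,3,5\}$ it can be an infinite-dimensional $\mathbb F_p$-vector space.
\end{theorem}

The positive half follows quickly from \cite{Ber21b,ABL22}, so the content is in the examples. They persist for terminal singularities, and in higher dimension they occur in every characteristic.

\begin{theorem}[See Section \ref{s-terminal}]\label{t-terminal}
Let $\ell$ be the least positive integer with $\ell(\ell+1)/2\geq p-1$. There is an isolated $\Q$-factorial terminal singularity $x\in X$ over $k$, of dimension $\ell+2<\sqrt{2p}+3$, such that $\Cl(\widehat{\MO}_{X,x})$ is an infinite-dimensional $\mathbb F_p$-vector space. For $p=2$ it is a terminal 3-fold singularity.
\end{theorem}

All our singularities are quotients of affine space by a vector field. Aramova and Avramov \cite{AA86} studied the depth of such quotients. Posva computed their discrepancies \cite{Pos23} and used the vector field $\sum x_i^2\partial_{x_i}$ to obtain terminal singularities which are not $(S_3)$ \cite{Pos25}. The failure of $(S_3)$ means that $H^2_\m\neq0$, and this only provides infinitesimal deformations of line bundles. To obtain actual line bundles we look for classes of \emph{positive degree} in $H^2_\m$, as in the work of Danilov and Flenner on class groups of completions \cite{Dan68,Fle81}. This leads to the following criterion.

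\begin{theorem}\label{t-criterion}
Give $S=k[x_1,x_2,x_3]$ positive weights $w_1,w_2,w_3$ with greatest common divisor $1$. Let $\delta$ be a homogeneous $k$-derivation of degree $e>0$ such that $\delta^p=h\delta$ for some $h\in S$. Suppose that
\begin{enumerate}
\item the zero locus of $\delta$ has dimension at most $1$ and meets $(h=0)$ only at the origin;
\item $w_1+w_2+w_3>(p-1)e$;
\item there is a homogeneous $g\in S\setminus\delta(S)$ with $\delta^{p-1}g=hg$ and $\deg g>e$.
\end{enumerate}
Then $X=\Spec(\ker\delta)$ is $\Q$-factorial and klt, and the class group of its completion at the vertex is an infinite-dimensional $\mathbb F_p$-vector space.
\end{theorem}

For example, in characteristic $5$ the criterion applies to
\[
\delta=y\,\partial_x+(xy+z^2)\,\partial_y+xz\,\partial_z .
\]

The article is organised as follows. Section \ref{s-prelims} contains the facts on quotients by derivations and on 3-folds which we use. In Section \ref{s-graded} we study the weighted blow-up and the local cohomology of a graded quotient, and prove Theorem \ref{t-criterion}. In Section \ref{s-3folds} we exhibit one derivation for each of $p=2,3,5$ and deduce Theorems \ref{t-cl} and \ref{t-bpf}. Theorem \ref{t-terminal} is proved in Section \ref{s-terminal}.

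\section{Preliminaries}\label{s-prelims}

\subsection{Notation}
We follow \cite{KM98} for the singularities of the MMP. Let $(X,\Delta)$ be a pair, $F$ a prime divisor over $X$ and $c>0$. The \emph{log discrepancy} of the valuation $v=c\cdot\ord_F$ is
\[
A_{X,\Delta}(v):=c\,\bigl(a(F,X,\Delta)+1\bigr).
\]
If $v$ is a divisorial valuation of a finite extension of $k(X)$, then $A_{X,\Delta}(v)$ refers to its restriction to $k(X)$. The same applies to the order $v(D)$ of a $\Q$-Cartier divisor $D$. The coordinate hyperplanes form a log canonical boundary on $\mathbb A^n$, so every divisorial valuation with a centre on $\mathbb A^n$ satisfies
\begin{equation}\label{e-toric}
A_{\mathbb A^n}(v)\geq v(x_1)+\dots+v(x_n).
\end{equation}

\subsection{Quotients by $p$-closed derivations}

\begin{setting}\label{set-der}
Let $S=k[x_1,\dots,x_n]$ with $n\geq2$. Let $\delta$ be a $k$-derivation of $S$ such that $\delta^p=h\delta$ for some $h\in S$, and whose zero locus $Z(\delta)=(\delta x_1=\dots=\delta x_n=0)$ has codimension at least $2$. We set $R=\ker\delta$ and $X=\Spec R$, and we write $K'\subset K$ for the fraction fields of $R\subset S$.
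\end{setting}

The ring $R$ is normal and contains $S^p$. Hence it is finitely generated, and $\mathbb A^n\to X$ is a finite homeomorphism. The next two lemmas are standard.

\begin{lemma}\label{l-trace}
We have $[K:K']=p$. The operator $T:=\delta^{p-1}-h$ is a non-zero $R$-linear map $S\to R$, and $T\circ\delta=0$. Let $\mathfrak q$ be a prime of $S$ and put $\mathfrak p=\mathfrak q\cap R$.
\begin{enumerate}
\item If $\mathfrak q\notin Z(\delta)$, then $R_{\mathfrak p}$ is regular.
\item If $\mathfrak q\notin Z(\delta)$ or $h\notin\mathfrak q$, then $(\ker T)_{\mathfrak p}=\delta(S)_{\mathfrak p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\delta$ commutes with $\delta^p=h\delta$, we have $\delta h=0$. Therefore $\delta\circ T=T\circ\delta=0$. Note also that $S_{\mathfrak p}=S_{\mathfrak q}$.

Suppose that $u=\delta x_i$ is a unit at $\mathfrak q$, and put $D=u^{-1}\delta$. By Hochschild's formula \cite[Theorem 25.5]{Mat86}, $D^p$ is a multiple of $D$. Since $Dx_i=1$, it is zero. By \cite[Theorem 27.3]{Mat86}, $S_{\mathfrak q}$ is free over $R_{\mathfrak p}$ with basis $1,x_i,\dots,x_i^{p-1}$. This gives $[K:K']=p$, and (a) follows by flat descent.

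The operators $1,D,\dots,D^{p-1}$ are linearly independent over $K$, and the coefficient of $D^{p-1}$ in $T$ is $u^{p-1}$. Thus $T\neq0$. The quotient of $S_{\mathfrak q}$ by $\delta(S_{\mathfrak q})=uD(S_{\mathfrak q})$ is free of rank one over $R_{\mathfrak p}$, so $T$ is injective on it. This proves (b) when $\mathfrak q\notin Z(\delta)$. Finally, if $h\notin\mathfrak q$ and $Tg=0$, then $g=\delta(h^{-1}\delta^{p-2}g)$.
\end{proof}

\begin{lemma}\label{l-torsion}
Let $B$ be a local ring of a variety \'etale over $X$, or the completion of such a ring. Then $\Cl(B)$ is killed by $p$.
\end{lemma}

\begin{proof}
The ring $B$ is normal by excellence. The ring $B\otimes_RS$ is regular and local, it is finite over $B$, and its $p$-th powers lie in $B$. The unique prime over a height one prime $\mathfrak p\subset B$ is generated by an element $s$, and the divisor of $s^p\in B$ is either $[\mathfrak p]$ or $p[\mathfrak p]$.
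\end{proof}

\subsection{Discrepancies of quotients}
A divisorial valuation of $K$ is \emph{normalised} if its value group is $\Z$. Since $K/K'$ is purely inseparable, prime divisors $F$ over $X$ correspond bijectively to normalised divisorial valuations $v$ of $K$ with a centre on $\mathbb A^n$. We have $v|_{K'}=\rho(v)\cdot\ord_F$, where $\rho(v)\in\{1,p\}$. The order of $\delta$ along $v$ is
\[
v(\delta):=\min\{v(\delta s)-v(s)\mid s\in K^*\}.
\]
We use the discrepancy formula of Posva in the following form.

\begin{proposition}\label{p-discrepancy}
In Setting \ref{set-der}, for $v$ as above,
\[
A_X(v)=A_{\mathbb A^n}(v)-(p-1)\,v(\delta).
\]
Moreover, if $\rho(v)=p$ and $v(s)$ is prime to $p$, then $v(\delta s)-v(s)=v(\delta)$.
\end{proposition}

\begin{proof}
Write $v=\ord_G$ and let $t$ be a uniformiser. Write $\delta=t^m\delta_0$, where $\delta_0$ preserves the valuation ring $\MO_v$ and $\delta_0(\MO_v)\not\subset(t)$. The divisor $G$ is called invariant if $\delta_0t\in(t)$. By \cite[Theorem 4.2.5]{Pos23}, recalled in \cite[Section 2.2]{Pos25},
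\[
a(F,X)=
\begin{cases}
a(G,\mathbb A^n)-(p-1)m & \text{if $G$ is invariant,}\\
\frac1p\bigl(a(G,\mathbb A^n)-(p-1)m\bigr) & \text{otherwise.}
\end{cases}
\]

If $\rho(v)=1$, we can take $t\in K'$. Then $\delta_0t=0$, so $G$ is invariant and $v(\delta)=m$.

If $\rho(v)=p$, every $s\in K$ can be written as $\sum_{i<p}c_it^i$ with $c_i\in K'$, and the non-zero terms have distinct values modulo $p$. From
\[
\delta s=\frac{\delta t}{t}\sum_i ic_it^i
\]
we see that $\delta_0t$ is a unit, that $v(\delta)=v(\delta t)-1=m-1$, and that the last assertion holds. In both cases, substitution gives the formula for $A_X(v)$.
\end{proof}

\subsection{Results on 3-folds and approximation}

\begin{theorem}\label{t-known}
Let $Z$ be a normal quasi-projective 3-fold over $k$.
\begin{enumerate}
\item \textup{\cite{CP08,CP09}} There is a projective resolution $W\to Z$ which is an isomorphism over the smooth locus, and for which the preimage of the singular locus is a simple normal crossing divisor.
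\item \textup{\cite{HW22}} Let $p=5$, let $W\to Z$ be projective and birational, and let $(W,\Theta)$ be a $\Q$-factorial klt pair. Then there is a $(K_W+\Theta)$-MMP over $Z$ which ends with a minimal model.
\item \textup{\cite[Section 4.1]{Ber21b}, \cite[Theorem 1.1]{ABL22}} Let $p>5$, let $Z$ be klt, and let $\pi\colon W\to Z$ be a projective birational morphism with $W$ normal. Then every $\pi$-numerically trivial line bundle on $W$ is pulled back from $Z$.
\end{enumerate}
\end{theorem}

We also need Artin approximation, applied to the functor $X'\mapsto\Pic(W\times_XX')$.

\begin{theorem}[{\cite[Theorem 1.12]{Art69}}]\label{t-artin}
Let $W\to X$ be a projective morphism of varieties over $k$, let $x\in X$ be a closed point and let $c>0$. Given a line bundle $\widehat M$ on $W\times_X\Spec\widehat{\MO}_{X,x}$, there are an \'etale neighbourhood $(X',x')$ of $x$ and a line bundle on $W\times_XX'$ which is isomorphic to $\widehat M$ modulo $\m_x^c$.
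\end{theorem}

\section{Divisor classes on graded quotients}\label{s-graded}

\begin{setting}\label{set-graded}
In addition to Setting \ref{set-der}, we assume that
\begin{enumerate}
\item the variables $x_i$ have positive weights $w_i$ with greatest common divisor $1$, and $\delta$ is homogeneous of degree $e>0$;
\item the origin is the only common zero of $\delta x_1,\dots,\delta x_n$ and $h$.
\end{enumerate}
Then $h$ is homogeneous of degree $(p-1)e$ and $R$ is a graded ring. We denote by $\m$ its irrelevant ideal, by $0\in X$ the vertex and by $\widehat R$ the $\m$-adic completion. We set
\[
a:=w_1+\dots+w_n-(p-1)e,
\]
and we let $r\in\{1,p\}$ be the greatest common divisor of the degrees occurring in $R$.
\end{setting}

\subsection{Singularities of the weighted blow-up}
Let $V=\Proj R$ and let $\MO_V(j)$ be the sheaf associated with $R(j)$. The weighted blow-up of the vertex is
\[
f\colon Y:=\Spec_V\bigoplus_{j\geq0}\MO_V(j)\longrightarrow X.
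\]
It is projective and birational, $Y$ is normal, and $f$ is an isomorphism outside the zero section $E\simeq V$.

Fix a positive multiple $N$ of $pw_1\cdots w_n$ and put $u_i=x_i^{N/w_i}\in R_N$. Then $Y$ is covered by the spectra of the rings $R[u_i^{-1}]_{\geq0}$. On the $i$-th chart the ideal $(u_1,\dots,u_n)\MO_Y$ is generated by $u_i$, whose divisor is $\frac NrE$. Hence $E$ is $\Q$-Cartier and $-E$ is $f$-ample. For a valuation $v$ of $K$ with a centre on $\mathbb A^n$ we obtain
\begin{equation}\label{e-mu}
v(E)=r\mu(v),\qquad\text{where }\mu(v):=\min_i\frac{v(x_i)}{w_i}.
\end{equation}

\begin{lemma}\label{l-primary}
Let $g_1,\dots,g_s$ be weighted homogeneous polynomials in $x_1,\dots,x_n$ whose only common zero is the origin. Let $v$ be a real valuation which is non-negative on $k[x_1,\dots,x_n]$. Then $v(g_j)=\mu(v)\deg g_j$ for some $j$.
\end{lemma}

\begin{proof}
Every homogeneous $g$ satisfies $v(g)\geq\mu(v)\deg g$. A power of each $x_i$ is a homogeneous combination of the $g_j$. If the inequality were strict for all $g_j$, it would therefore be strict for all $x_i$, contrary to the definition of $\mu(v)$.
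\end{proof}

\begin{proposition}\label{p-klt}
In Setting \ref{set-graded} we have $K_Y+E=f^*K_X+\frac arE$, and $(Y,E)$ is log canonical. If $a>0$, then $X$ and $Y$ are klt.
\end{proposition}

\begin{proof}
The monomial valuation $v_0$ with weights $w_i$ restricts to $r\cdot\ord_E$. It satisfies $A_{\mathbb A^n}(v_0)=\sum w_i$ and $v_0(\delta)=e$. Thus the first formula follows from Proposition \ref{p-discrepancy}.

Let $v$ be any normalised divisorial valuation of $K$ with a centre on $\mathbb A^n$, and put $\mu=\mu(v)$. We claim that $v(\delta)\leq e\mu$. By Lemma \ref{l-primary} there are two cases. If $v(\delta x_i)=(w_i+e)\mu$ for some $i$, then $v(\delta)\leq v(\delta x_i)-v(x_i)\leq e\mu$. Otherwise $v(h)=(p-1)e\mu$, and the claim follows from
\[
p\,v(\delta)\leq v(\delta^p)=v(h)+v(\delta).
\]

Combining the claim with Proposition \ref{p-discrepancy} and \eqref{e-toric}, we get
\begin{equation}\label{e-bound}
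A_X(v)\geq A_{\mathbb A^n}(v)-(p-1)e\mu\geq a\mu.
\end{equation}
By \eqref{e-mu}, $A_{Y,E}(v)=A_X(v)-a\mu\geq0$, so $(Y,E)$ is log canonical.

Assume $a>0$. If $\mu>0$, then $A_X(v)>0$ by \eqref{e-bound}, and $A_Y(v)\geq v(E)>0$. If $\mu=0$, then $A_Y(v)=A_X(v)\geq A_{\mathbb A^n}(v)>0$.
\end{proof}

\subsection{Local cohomology in positive degree}

\begin{lemma}\label{l-cohomology}
In Setting \ref{set-graded} the following hold.
\begin{enumerate}
\item $H^n_\m(R)_j=0$ for $j>-a$.
\item If $g\in S\setminus\delta(S)$ is homogeneous and $\delta^{p-1}g=hg$, then $H^2_\m(R)_{\deg g-e}\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $T\colon S\to R$ of Lemma \ref{l-trace} has degree $(p-1)e$, and its cokernel has dimension less than $n$. As $H^n_\m$ is right exact, $T$ induces a surjection $H^n_\m(S)\to H^n_\m(R)$. The module $H^n_\m(S)$ vanishes in degrees greater than $-\sum w_i$, which gives (a).

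By Lemma \ref{l-trace}(b), the class of $g$ in $S/\delta(S)$ is supported at the vertex. It is thus a non-zero element of $H^0_\m(S/\delta(S))$. Since $H^0_\m(S)=H^1_\m(S)=0$, the exact sequences
\[
0\to\delta(S)\to S\to S/\delta(S)\to0,\qquad
0\to R\to S\xrightarrow{\ \delta\ }\delta(S)\to0
\]
give injections $H^0_\m(S/\delta(S))\hookrightarrow H^1_\m(\delta(S))\hookrightarrow H^2_\m(R)$. The first preserves degrees and the second lowers them by $e$. This proves (b).
\end{proof}

\subsection{Line bundles on the completion}
Set $\widehat Y=Y\times_X\Spec\widehat R$, which is normal by excellence, and
\[
P:=\ker\bigl(\Pic(\widehat Y)\to\Pic(E)\bigr).
\]

\begin{proposition}\label{p-pic}
In Setting \ref{set-graded}, restriction to $\widehat Y\setminus E$ embeds $P$ in $\Cl(\widehat R)$. In particular, $P$ is killed by $p$. If $H^3_\m(R)_j=0$ for all $j>0$ and $H^2_\m(R)_d\neq0$ for some $d>0$, then $P$ is infinite.
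\end{proposition}

\begin{proof}
A line bundle with trivial image in $\Cl(\widehat R)$ has the form $\MO_{\widehat Y}(mE)$. If it lies in $P$, then $m=0$, because $-E|_E$ is ample and $\dim E>0$. Together with Lemma \ref{l-torsion}, this proves the first two assertions.

For $j\geq1$, let $Y_j\subset Y$ be defined by the ideal $\mathcal I_j=\bigoplus_{i\geq j}\MO_V(i)$, so that $Y_1=E$. We have $\m^j\MO_Y\subset\mathcal I_j$ and $\mathcal I_{Nj}=(u_1,\dots,u_n)^j\MO_Y$. Hence the ideals $\mathcal I_j$ define the $\m$-adic topology. By Grothendieck's existence theorem, $\Pic(\widehat Y)\to\varprojlim\Pic(Y_j)$ is surjective.

As $R$ is normal of dimension at least $2$, we have $H^0(V,\MO_V(j))=R_j$ and $H^i(V,\MO_V(j))=H^{i+1}_\m(R)_j$ for $i>0$. For $j\geq1$ there is an exact sequence
\[
0\to\MO_V(j)\xrightarrow{\,s\mapsto1+s\,}\MO_{Y_{j+1}}^*\to\MO_{Y_j}^*\to1.
\]
It remains exact on global sections, because $H^0(\MO_{Y_j})=R/R_{\geq j}$. We obtain
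\[
0\to H^2_\m(R)_j\to\Pic(Y_{j+1})\to\Pic(Y_j)\to H^3_\m(R)_j=0.
\]
Thus every line bundle on $Y_{d+1}$ extends to $\widehat Y$. In particular, the image of $P$ in $\Pic(Y_{d+1})$ contains $H^2_\m(R)_d$. This is a non-zero vector space over the infinite field $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-criterion}]
Hypothesis (a) places us in Setting \ref{set-graded} with $n=3$, and (b) says that $a>0$. By Lemma \ref{l-torsion} and Proposition \ref{p-klt}, $X$ is $\Q$-factorial and klt, and $\Cl(\widehat R)$ is an $\mathbb F_p$-vector space. By Lemma \ref{l-cohomology}, the hypotheses of Proposition \ref{p-pic} hold with $d=\deg g-e$. Hence $P\subset\Cl(\widehat R)$ is infinite.
\end{proof}

\section{Class groups and base point freeness for klt 3-folds}\label{s-3folds}

\subsection{Three derivations}

\begin{proposition}\label{p-examples}
The following data on $k[x,y,z]$ satisfy the hypotheses of Theorem \ref{t-criterion}.
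\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c|c}
p&\delta&\text{weights}&e&a&g&\deg g-e\\ \hline
2&x^2\partial_x+y^4\partial_y+z^6\partial_z&(15,5,3)&15&8&y^2z^4&7\\
3&x^2\partial_x+z^6\partial_y+y\partial_z&(5,7,2)&5&4&z^3&1\\
5&y\partial_x+(xy+z^2)\partial_y+xz\partial_z&(2,4,3)&2&1&z&1
\end{array}
\]
In each case $r=1$. For $p=2,3$ the quotient is smooth outside the vertex.
\end{proposition}

\begin{proof}
Homogeneity and the numerical entries are immediate.

Let $p=2$ or $3$. Then $\delta^px=p!\,x^{p+1}=0$. For $p=2$, both $\delta y$ and $\delta z$ are squares. For $p=3$, $\delta^2z=\delta y$ is a cube. Hence $\delta^p=0$ and $h=0$. The ideal $J=(\delta x,\delta y,\delta z)$ is $(x^2,y^4,z^6)$ or $(x^2,y,z^6)$, so $Z(\delta)$ is the origin. The element $g$ is a $p$-th power, so $\delta g=0$. It does not lie in $J$, which contains $\delta(S)$.

Let $p=5$ and put
\[
h=x^4+x^2y+4y^2+2xz^2.
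\]
Differentiating repeatedly and reducing modulo $5$, we find
\begin{align*}
\delta x&=y, & \delta z&=xz,\\
\delta^2x&=xy+z^2, & \delta^2z&=(x^2+y)z,\\
\delta^3x&=x^2y+y^2+3xz^2, & \delta^3z&=(x^3+4xy+z^2)z,\\
\delta^4x&=x^3y+4xy^2+2x^2z^2, & \delta^4z&=hz,\\
\delta^5x&=hy.
\end{align*}
Furthermore,
\[
\delta h=5x^3y+10xy^2+5x^2z^2+10yz^2=0.
\]
It follows that $\delta^5y=\delta(\delta^5x)=h\,\delta y$ and $\delta^5z=h\,\delta z$. The derivations $\delta^5$ and $h\delta$ agree on the variables, so they are equal. The zero locus of $\delta$ is the line $y=z=0$, on which $h$ restricts to $x^4$. We have seen that $\delta^4z=hz$. Finally, $z\notin\delta(S)$, because $z$ has degree $3$, $\delta$ has degree $2$ and $S_1=0$.

If $r$ were equal to $p$, then $H^2_\m(R)$ would be concentrated in degrees divisible by $p$. This is excluded by Lemma \ref{l-cohomology}(b) and the last column of the table. The final assertion follows from Lemma \ref{l-trace}(a).
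\end{proof}

\begin{remark}
The derivation for $p=5$ is built from Posva's vector field $\sum_{i=1}^3t_i^2\partial_{t_i}$. We restrict it to symmetric polynomials, adjoin a square root of $t_1t_2t_3$, add a multiple of the Euler vector field and rescale. The Euler term is chosen so that a class of positive degree appears in $H^2_\m$.
\end{remark}

\subsection{Finite generation of class groups}

\begin{proof}[Proof of Theorem \ref{t-cl}]
For $p\leq5$, combine Theorem \ref{t-criterion} and Proposition \ref{p-examples}.

Let $p>5$. We may assume that $X$ is affine. Choose a projective resolution $W\to X$, and let $F$ be the fibre over $x$. The scheme $\widehat W=W\times_X\Spec\widehat{\MO}_{X,x}$ is regular, so $\Cl(\widehat{\MO}_{X,x})$ is a quotient of $\Pic(\widehat W)$. The group of line bundles on $F$ modulo numerical equivalence is finitely generated. It is therefore enough to show that a line bundle $\widehat M$ on $\widehat W$ with $\widehat M|_F\equiv0$ is trivial.

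Fix $c>0$, and let $M$ be an approximation of $\widehat M$ modulo $\m_x^c$ over an \'etale neighbourhood $(X',x')$, as in Theorem \ref{t-artin}. The set of points of $X'$ over which $M$ is numerically trivial is constructible and stable under generisation, and it contains $x'$. After shrinking, we may assume that it is all of $X'$. By Theorem \ref{t-known}(c), $M$ is pulled back from $X'$. Hence $\widehat M/\m_x^c\widehat M$ is trivial for every $c$.

The images of $H^0(\widehat M/\m_x^c\widehat M)$ in the finite-dimensional space $H^0(F,\widehat M|_F)$ stabilise, and each contains a nowhere vanishing section. By the theorem on formal functions, the stable image lifts to $H^0(\widehat W,\widehat M)$. A section without zeros on $F$ trivialises $\widehat M$.
\end{proof}

\subsection{Failure of the base point free theorem}
We now algebraise a non-zero element of $P$ and compactify. The next lemma takes care of projectivity.

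\begin{lemma}\label{l-projective}
Let $Z_0$ be a normal projective variety and let $z\in Z_0$ be a closed point with $\Q$-factorial local ring. Let $\pi\colon Z\to Z_0$ be a proper birational morphism of normal varieties which is an isomorphism near $z$ and is projective over $Z_0\setminus\{z\}$. Then $Z$ is projective.
\end{lemma}

\begin{proof}
Choose a relatively ample Cartier divisor on $Z\setminus\pi^{-1}(z)$. Its closure in $Z$ is $\Q$-Cartier. It is $\pi$-ample, since this can be checked locally on $Z_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-bpf}]
Let $X_0$ be the quotient from Proposition \ref{p-examples}, and let $Y_0\to X_0$ be its weighted blow-up. The group $P$ is non-zero and killed by $p$. By the proof of Proposition \ref{p-pic}, it has an element which is non-trivial on some infinitesimal neighbourhood of $E$.

Apply Theorem \ref{t-artin} to this element, with $c$ large. We get an affine \'etale neighbourhood $(X',x')$ of the vertex and a line bundle $M'$ on $Y'=Y_0\times_{X_0}X'$ whose pull-back $\widehat M$ to $\widehat Y_0$ is a non-zero element of $P$. We may assume that $X'$ is irreducible and that $x'$ is its only point over the vertex. By Lemma \ref{l-torsion} and Proposition \ref{p-klt}, $X'$ is $\Q$-factorial and klt. We identify $U:=X'\setminus\{x'\}$ with $Y'\setminus E$.

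\emph{Step 1: there is a projective $\Q$-factorial klt 3-fold $Z$, containing $X'$ as an open subset, such that $M'|_U$ extends to a line bundle on $Z\setminus\{x'\}$.}

As $U$ is quasi-affine, $M'|_U\simeq\MO_U(-D)$ for an effective Cartier divisor $D$. Let $Z_0$ be a normal projective compactification of $X'$. Take the normalised blow-up of $Z_0\setminus\{x'\}$ along the schematic closure of $D$, which does not change $U$, and glue $X'$ back in. The resulting variety $Z_1$ is projective by Lemma \ref{l-projective}, and $M'|_U$ extends to $Z_1\setminus\{x'\}$.

If $p=2$ or $3$, then $U$ is smooth. We resolve $Z_1\setminus\{x'\}$ by Theorem \ref{t-known}(a), glue $X'$ back in and apply Lemma \ref{l-projective} again.

If $p=5$, let $W\to Z_1$ be a resolution as in Theorem \ref{t-known}(a), with reduced exceptional divisor $\Theta$. Let $Z\to Z_1$ be a minimal model of $(W,(1-\varepsilon)\Theta)$ for a small rational $\varepsilon>0$, given by Theorem \ref{t-known}(b). It is projective, $\Q$-factorial and klt. Since $X'$ is klt, over $X'$ the divisor $K_W+(1-\varepsilon)\Theta$ is relatively numerically equivalent to an effective divisor with support $\Theta$. By the negativity lemma, $Z\to Z_1$ is small over $X'$. As $X'$ is $\Q$-factorial, it is an isomorphism there.

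\emph{Step 2: construction of $Y$ and $L$.}

Glue $Y'$ and $Z\setminus\{x'\}$ along $U$ to obtain $f\colon Y\to Z$. The divisor $-E$ is $\Q$-Cartier and $f$-ample. Hence $Y$ is projective and $\Q$-factorial, and $f$ has relative Picard number one. By Propositions \ref{p-klt} and \ref{p-examples}, $Y$ is klt, $(Y,E)$ is log canonical and
\[
K_Y=f^*K_Z+(a-1)E,\qquad a\geq1.
\]
Thus $(Y,\frac12E)$ is klt and $-(K_Y+\frac12E)$ is $f$-ample.

By Step 1, $M'$ extends to a line bundle $\MO_Y(M)$. The divisor $M-f^*f_*M$ is a multiple of $E$ and is numerically trivial on $E$, so it is zero. Let $H$ be a sufficiently ample Cartier divisor on $Z$ and set $L=M+f^*H$. Then
\[
L=f^*(H+f_*M),\qquad L-K_Y=f^*(H+f_*M-K_Z)-(a-1)E.
\]
Both divisors are nef and big, which proves (a). We also have $L\equiv_f0$. The pull-back of $\MO_Y(L)$ to $\widehat Y_0$ is $\widehat M$, which is not trivial, so $\MO_Y(L)$ does not descend to $Z$. This proves (c).

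\emph{Step 3: the base locus.}

Suppose that a section of $\MO_Y(mL)$ does not vanish identically on $E$. Since $\MO_Y(mL)|_E$ is trivial and $E$ is a projective variety, the section has no zeros on $E$. It therefore trivialises $\widehat M^{\otimes m}$. As $\widehat M$ has order $p$, we conclude that $p$ divides $m$. This proves (b).
\end{proof}

\section{Terminal counterexamples in every characteristic}\label{s-terminal}

In dimension greater than three, Lemma \ref{l-cohomology} no longer controls the obstruction space $H^3_\m(R)$. We avoid it by constructing a terminal singularity which retracts onto a surface singularity with infinite class group.

\subsection{Construction}
Let $\ell$ be as in Theorem \ref{t-terminal}, and note that $\ell<p$. The derivation $\sum_{i=1}^\ell t_i^2\partial_{t_i}$ has zero $p$-th power and preserves the ring of symmetric polynomials. In terms of the elementary symmetric polynomials $x_1,\dots,x_\ell$, with $x_{\ell+1}=0$, its restriction is
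\[
\delta_1=\sum_{i=1}^\ell\bigl(x_1x_i-(i+1)x_{i+1}\bigr)\partial_{x_i}.
\]
It is homogeneous of degree $1$ for the weights $\deg x_i=i$.

The only zero of $\delta_1$ is the origin. Indeed, at a zero with $x_1\neq0$ we would get $x_\ell=x_{\ell-1}=\dots=x_1=0$ successively. Hence $x_1=0$, and then $ix_i=0$ for $2\leq i\leq\ell<p$.

On $S=k[x_1,\dots,x_\ell,y,z]$ we consider
\[
\delta=\delta_1+\delta_2,\qquad\text{where }\delta_2=y^{2p}\partial_y+z^{3p}\partial_z.
\]
The two summands commute and have zero $p$-th power, so $\delta^p=0$. The zero locus of $\delta$ is the origin. By Lemmas \ref{l-trace} and \ref{l-torsion}, the spectrum $X$ of $R=\ker\delta$ is $\Q$-factorial and smooth outside the image $0$ of the origin.

\begin{proposition}\label{p-terminal}
The variety $X$ is terminal.
\end{proposition}

\begin{proof}
It suffices to consider divisors $F$ with centre $0$. Let $v$ be the corresponding normalised valuation of $K$. We must show that $A_X(v)>\rho(v)$.

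Put $\mu=\min_iv(x_i)/i$. By Lemma \ref{l-primary}, applied to the polynomials $\delta_1x_i\in k[x_1,\dots,x_\ell]$, there is an index $i$ with $v(\delta x_i)=(i+1)\mu$. Hence $v(\delta)\leq\mu$, and
\[
\sum_{i=1}^\ell v(x_i)\geq\frac{\ell(\ell+1)}2\,\mu\geq(p-1)\,v(\delta).
\]
Proposition \ref{p-discrepancy} and \eqref{e-toric} now give
\[
A_X(v)\geq v(y)+v(z)\geq2.
\]
This is enough if $\rho(v)=1$, or if $p$ divides $v(y)$ or $v(z)$. In the remaining case, the last part of Proposition \ref{p-discrepancy} gives
\[
(2p-1)\,v(y)=v(\delta)=(3p-1)\,v(z).
\]
The integers $2p-1$ and $3p-1$ are coprime, so $v(y)\geq3p-1>p$.
\end{proof}

\subsection{Retraction onto a surface}

\begin{proof}[Proof of Theorem \ref{t-terminal}]
By Proposition \ref{p-terminal} and Lemma \ref{l-torsion}, it remains to show that $\Cl(\widehat R)$ is infinite.

Let $R_2\subset k[y,z]$ be the kernel of $\delta_2$. With weights $(3p-1,2p-1)$ and $e=(2p-1)(3p-1)$, it belongs to Setting \ref{set-graded} with $n=2$ and $h=0$. The monomial $g=y^pz^{2p}$ is killed by $\delta_2$. It is not in the ideal $(y^{2p},z^{3p})$, which contains the image of $\delta_2$. Moreover,
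\[
\deg g-e=p^2+2p-1>0.
\]
Since $R_2$ has dimension $2$, its third local cohomology vanishes. By Lemma \ref{l-cohomology}(b) and Proposition \ref{p-pic}, $\Cl(\widehat R_2)$ is infinite.

The inclusion $k[y,z]\subset S$ and the quotient map $S\to S/(x_1,\dots,x_\ell)=k[y,z]$ commute with the derivations. They induce local morphisms
\[
\Spec\widehat R_2\xrightarrow{\ \iota\ }\Spec\widehat R\xrightarrow{\ q\ }\Spec\widehat R_2
\]
with $q\circ\iota=\mathrm{id}$. Let $U$ and $U_2$ be the punctured spectra of $\widehat R$ and $\widehat R_2$. Both are regular, so $\Pic(U)=\Cl(\widehat R)$ and $\Pic(U_2)=\Cl(\widehat R_2)$. We have $\iota(U_2)\subset q^{-1}(U_2)\subset U$. If $M$ is a line bundle on $U_2$, then $q^*M$ extends from $q^{-1}(U_2)$ to the regular scheme $U$, and the extension pulls back to $M$ under $\iota$. Thus $\Cl(\widehat R)$ surjects onto $\Cl(\widehat R_2)$.
\end{proof}

\begin{question}
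Our only terminal example of dimension three is in characteristic $2$. Are there terminal 3-fold singularities in characteristic $3$ or $5$ whose completions have infinitely many torsion divisor classes?
\end{question}

\begin{remark}
The dimension in Theorem \ref{t-terminal} grows like $\sqrt{2p}$, as it does for the non-Cohen--Macaulay quotients of Yasuda \cite{Yas19}. Our results therefore do not decide whether klt singularities of a fixed dimension $n\geq4$ have finitely generated class groups once $p$ is large.
\end{remark}

\end{document}
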